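\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\mE}{\mathbb E}
\newcommand{\mF}{\mathbb F}
\newcommand{\mP}{\mathbb P}
\newcommand{\mR}{\mathbb R}
\newcommand{\mT}{\mathbb T}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\disc}{disc}

\title{Bias and rank on finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We extend the principle that bias implies low rank from vector spaces to all finite groups, abelian or not, with bounds independent of the group. A polynomial of degree $d$ and bias $\delta$ takes $O_{d,\ep}(\delta^{-d-\ep})$ values, and it is determined exactly by $O_d(\log(2/\delta)^{d-1})$ of its derivatives. The first statement extends Hua's inequality, and its exponent $d$ is optimal. As an application we show that, for total Boolean functions of bounded degree and any number of players in the number-on-forehead model, deterministic communication complexity is polynomially bounded by the discrepancy lower bound. The deterministic, nondeterministic, randomized and quantum complexities of such functions are therefore polynomially related.
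\end{abstract}
\maketitle

\section{Introduction}

In \cite{gt} Green and Tao identified the obstruction to the equidistribution of a polynomial in many variables over a finite field: it is built out of a few polynomials of lower degree. We write $\mT=\mR/\mZ$, $e(t)=e^{2\pi it}$, and $\mE_{x\in X}$ for the average over a finite set $X$.

\begin{definition}[Bias]
For $f:X\to\mT$ we set $b(f)=\mE_{x\in X}\,e(f(x))$ and $\bias(f)=|b(f)|$. We regard $\mZ/q\mZ$ as the subgroup $\frac1q\mZ/\mZ$ of $\mT$.
\end{definition}

\begin{theorem}[Green--Tao]\label{gt}
If $f:\mF_p^n\to\mF_p$ has degree $d<p$ and $\bias(f)\ge\delta$, then $f$ is a function of $C(p,d,\delta)$ polynomials of degree $<d$.
\end{theorem}

Their starting point was a lemma of Bogdanov and Viola \cite{bv}, by which a biased function is \emph{approximated} by a function of a few of its derivatives. Kaufman and Lovett \cite{kl} removed the condition $d<p$, and Bhowmick and Lovett \cite{bl} made the bound independent of the field. Tao and Ziegler \cite{tz} treated $\mT$-valued polynomials on $\mF_p^n$. These proofs go through regularity lemmas, and their bounds are of Ackermann type or ineffective. When $d<p$ one can pass to multilinear forms instead. In this way Mili\'cevi\'c \cite{mi} and Janzer \cite{ja} obtained bounds polynomial in $\log(1/\delta)$, and Moshkovitz and Zhu \cite{mz} obtained quasi-linear ones.

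Polynomials make sense on any group, and one may ask whether Theorem \ref{gt} needs a field at all. Eberhard and Sabatini \cite{es} described biased \emph{multilinear} maps of finite abelian groups. This does not answer the question, because a polynomial cannot be recovered from its multilinear form when $d!$ is not invertible. Kazhdan and Ziegler \cite{kz} studied the bias of polynomials over $\mZ/p^l\mZ$ in terms of their reductions modulo $p$. To our knowledge no version of Theorem \ref{gt} that is uniform in the group has been proved, even for the groups $(\mZ/2^l\mZ)^n$.

We prove such a version for all finite groups. The general statement is in the next section. For polynomial congruences it reads as follows.

\begin{theorem}\label{special}
There is a constant $A=A(d)$ with the following property. Let $N,n\ge1$, let $f:(\mZ/N\mZ)^n\to\mZ/N\mZ$ be a polynomial of degree $\le d$, and suppose $\bias(f)\ge\delta>0$. Then $f$ is a function of at most $A\log(2/\delta)^{d-1}$ polynomials of degree $<d$, each of which takes at most $A\delta^{-d-1}$ values.
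\end{theorem}

The bound on the number of values has no counterpart over a fixed field, but here it is essential. On a cyclic group, every function is a function of a single linear polynomial.

We stress what is and is not improved over fields. For $\mF_p^n$ with $d<p$, the bound of \cite{mz} is better than ours, and \cite{mi,ja,mz} give the stronger conclusion that $f$ is a short sum of products. Our contribution concerns small primes, large exponents and non-abelian groups. It also matters that our lower degree polynomials are \emph{derivatives} of $f$, as in \cite{kl}. They therefore inherit any property of $f$ that is stable under translation and addition. We use this to prove Theorem \ref{comm} on communication complexity.

\section{Main theorem}

Throughout, $G$ is a non-trivial finite group and $p$ is the smallest prime dividing $|G|$. Let $I\subset\mZ[G]$ be the augmentation ideal, and put $I^0=\mZ[G]$. We extend every function $f:G\to\mT$ additively to $\mZ[G]$.

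\begin{definition}
\leavevmode
\begin{enumerate}
\item A \textbf{derivative of order $j$} of $f$ is a function
\[
x\mapsto f\big(x(h_1-1)\cdots(h_j-1)\big),\qquad h_1,\dots,h_j\in G.
\]
For $j=1$ this is $f(xh_1)-f(x)$.
\item $f$ is a \textbf{polynomial of degree $\le d$} if its derivatives of order $d+1$ vanish. Equivalently, $f(I^{d+1})=0$.
\item The \textbf{denominator} $\den(f)$ is the least $q\ge1$ for which $qf$ is constant. Equivalently, it is the order of the group $f(I)$.
\item The \textbf{rank} $\rk_d(f)$ is the least $r$ such that $f$ is a function of $r$ polynomials of degree $\le d-1$ with values in $\mZ/q\mZ$, where $q=\den(f)$. It is $\infty$ if there is no such $r$.
\end{enumerate}
\end{definition}

This is the usual notion of a polynomial map on a group; see \cite{pa}. Denominators of polynomials are finite by Lemma \ref{filtration} below. Since $I$ is a two-sided ideal, left and right translations preserve the degree. For the same reason, if $f$ has degree $\le d$, then a derivative of order $j$ has degree $\le d-j$, and the left difference
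\[
f^h(x)=f(hx)-f(x)=f((h-1)x)
\]
has degree $\le d-1$.

\begin{theorem}[Bias implies low rank]\label{main}
For $d\ge1$ there is a constant $A=A(d)$ such that the following holds. Let $f:G\to\mT$ be a polynomial of degree $\le d$ with $\bias(f)\ge p^{-s}$, where $s\ge1$. Then $f$ is a function of a collection of its derivatives of orders $1,\dots,d-1$, of which at most $(As)^j$ have order $j$. Consequently
\[
\rk_d(f)\le d\,(As)^{d-1}.
\]
\end{theorem}

\begin{theorem}[Bias implies small denominator]\label{hua}
For $d\ge1$ and $\ep>0$ there is a constant $C=C(d,\ep)$ such that every polynomial $f$ of degree $\le d$ on a finite group satisfies
\[
\bias(f)\le C\den(f)^{-1/d+\ep}.
\]
\end{theorem}

For cyclic groups this is Hua's inequality. The exponent $1/d$ cannot be improved when $d\ge2$: for a prime $\ell>d$, the polynomial $x^d$ on $\mZ/\ell^d\mZ$ has denominator $\ell^d$ and bias $1/\ell$. Theorem \ref{special} follows from the two theorems, with $s=\log_2(2/\delta)$ and $1/d-\ep=1/(d+1)$. As over a field, we also get a criterion for equidistribution.

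\begin{corollary}[Fibers of high rank maps]
Let $B$ be an abelian group of order $\le p^c$, let $s\ge1$, and let $F:G\to B$. Suppose that for every non-zero homomorphism $\chi:B\to\mT$ the function $\chi\circ F$ has degree $\le d$ and $\rk_d(\chi\circ F)>d(A(c+s))^{d-1}$. Then for every $a\in B$,
\[
\big|\,|B|\cdot\mP_{x\in G}(F(x)=a)-1\big|\le p^{-s}.
\]
\end{corollary}

\begin{proof}
By Fourier inversion the left side is at most $\sum_{\chi\ne0}\bias(\chi\circ F)$. By Theorem \ref{main} each term is less than $p^{-c-s}$.
\end{proof}

We do not claim that our bound on the rank is optimal. It shows that $f$ is constant on the cells of a partition into $p^{O_d(s^d)}$ parts, cut out by polynomials of lower degree.

\textbf{Question:} Do $p^{O_d(s)}$ parts suffice, on every finite group?

\subsection{An application to communication}
Let $G=G_1\times\dots\times G_k$ with $k\ge2$, and let $f:G\to\mZ/2\mZ$. The main example is a polynomial over $\mF_2$ whose variables are split into $k$ blocks. In the number-on-forehead model, player $i$ sees every coordinate except $x_i$. We write $D(f)$ for the number of bits the players must write on a blackboard, deterministically, in order to determine $f(x)$. For $k=2$ this is the usual two-party model.

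\begin{definition}
A \textbf{cylinder intersection} is a set $C_1\cap\dots\cap C_k\subset G$, where membership in $C_i$ does not depend on $x_i$. The \textbf{discrepancy} of $f$ is
\[
\disc(f)=\min_\lambda\max_C\Big|\sum_{x\in C}\lambda(x)(-1)^{f(x)}\Big|,
\]
where $\lambda$ runs over probability measures on $G$ and $C$ over cylinder intersections. We put $\sigma(f)=\log_2(2/\disc(f))\ge1$.
\end{definition}

\begin{theorem}[Discrepancy controls deterministic communication]\label{comm}
For $d\ge1$ there is a constant $C=C(d)$ such that for all $k\ge2$, every polynomial $f:G_1\times\dots\times G_k\to\mZ/2\mZ$ of degree $\le d$ satisfies
\[
D(f)\le C\,\sigma(f)^{d-1}.
\]
\end{theorem}

For fixed $k$, the quantity $\sigma(f)$ is, up to constants, a lower bound for randomized complexity \cite{bns}, for quantum complexity \cite{lss}, and for nondeterministic complexity (see Section \ref{sec-comm}). If $k>d$, we will see that $D(f)\le d+1$. So in bounded degree all of these measures are polynomially related to $D(f)$.

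Some hypothesis like bounded degree is needed. Randomness saves exponentially for the equality function when $k=2$, and also for more players \cite{bdpw}. The closest earlier results we know concern two players and functions of the special form $f(x+y)$ on $\mF_2^n$. For these, in bounded degree, Tsang, Wong, Xie and Zhang \cite{twxz} proved the log-rank conjecture, and Zhang \cite{zh} gave efficient quantum protocols by taking derivatives.

Here is the plan of the proof. In Section \ref{sec-den} we bound the denominator, first crudely by induction on the degree, and then sharply by a bootstrap. In Section \ref{sec-sample} we construct a small random set on \emph{every} translate of which $e(f)$ has nearly its global average. This makes the approximation of Bogdanov and Viola valid at all points at once. In Section \ref{sec-round} we round the approximation to an exact identity, which is possible because the denominator is small. No regularity lemma is needed. Section \ref{sec-comm} contains the proof of Theorem \ref{comm}.

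\section{Bounding the denominator}\label{sec-den}

We begin with an algebraic observation.

\begin{lemma}\label{filtration}
Let $f$ have degree $\le d$, and let $j,L\ge1$. Suppose that $f((g^L-1)u)=0$ for all $g\in G$ and $u\in I^{j-1}$. Then $L^df(I^j)=0$.
\end{lemma}

\begin{proof}
We have $g^L-1\equiv L(g-1)\pmod{I^2}$. So for $i\ge j$ and $u\in I^{i-1}$ we get $Lf((g-1)u)\in f(I^{i+1})$. The elements $(g-1)u$ span $I^i$, and hence $Lf(I^i)\subset f(I^{i+1})$. Apply this $d$ times.
\end{proof}

Taking $j=1$ and $L=|G|$ shows that $\den(f)$ is finite.

\begin{lemma}[A weak bound]\label{weak}
There is a constant $C_d\ge1$ such that if $f$ has degree $\le d$ and $\bias(f)\ge\delta>0$, then $\den(f)\le(2/\delta)^{C_d}$.
\end{lemma}

\begin{proof}
We use induction on $d$. If $d\le1$, then $f-f(1)$ is a homomorphism with non-zero bias, so it is zero.

Let $d\ge2$. Since $\bias(f)^2=\mE_{h\in G}\,b(f^h)$, a proportion at least $\delta^2/2$ of the $h\in G$ satisfy $\bias(f^h)\ge\delta^2/2$. For these $h$ the inductive hypothesis gives $\den(f^h)\le Q:=(4/\delta^2)^{C_{d-1}}$. Hence there is an integer $1\le m\le Q$ for which
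\[
N=\{h\in G: mf^h\text{ is constant}\}=\{h\in G: mf((h-1)I)=0\}
\]
has density at least $\delta^2/(2Q)$. The identity $hh'-1=(h-1)h'+(h'-1)$ shows that $N$ is a subgroup. Its index $\ell$ is at most $2Q/\delta^2$.

If $h$ lies in the $d$-th term $\gamma_d(G)$ of the lower central series, then $h-1\in I^d$. Thus $N\supset\gamma_d(G)$. Subgroups of the nilpotent group $G/\gamma_d(G)$ are subnormal, so $N$ is subnormal in $G$. Descending a subnormal chain, we find that $g^\ell\in N$ for every $g\in G$. Lemma \ref{filtration}, applied to $mf$ with $j=2$, now gives
\[
Mf(I^2)=0,\qquad M=m\ell^d.
\]

Put $L=d!\,M$. For $1\le i\le d$, the integer $\binom Li=\frac Li\binom{L-1}{i-1}$ is divisible by $M$. Therefore, for every $g\in G$,
\[
g^L-1=\sum_{i\ge1}\binom Li(g-1)^i\in MI+I^{d+1}.
\]
It follows that $f((g^L-1)I)=0$. In other words, $f(g^Lx)=f(x)+c_g$ for a constant $c_g$. Averaging gives $b(f)=e(c_g)b(f)$, and so $c_g=0$. By Lemma \ref{filtration} with $j=1$,
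\[
\den(f)\le L^d\le\big(d!\,Q\,(2Q/\delta^2)^d\big)^d.
\]
This is at most $(2/\delta)^{C_d}$ for a suitable $C_d$.
\end{proof}

To get the right exponent we use Hua's inequality in one variable \cite[Theorem 7.1]{va}. It states that if $a_1,\dots,a_d,m$ are integers with $m\ge1$ and $\gcd(a_1,\dots,a_d,m)=1$, then
\begin{equation}\label{onevar}
\Big|\mE_{t\in\mZ/m\mZ}\,e\Big(\frac{a_1t+\dots+a_dt^d}{m}\Big)\Big|\ll m^{-1/d+\ep}.
\end{equation}
Here and in the next proof, implied constants depend only on $d$ and $\ep$. The value of $\ep>0$ is arbitrarily small and may change from line to line.

\begin{proof}[Proof of Theorem \ref{hua}]
For $d=1$ a non-constant polynomial has bias zero, so let $d\ge2$. Call $\theta\in(0,1/d]$ \emph{admissible} if $\bias(f)\ll\den(f)^{-\theta+\ep}$ for all polynomials of degree $\le d$ on all finite groups. By Lemma \ref{weak}, some $\theta=\theta(d)$ is admissible. It is therefore enough to show that if $\theta$ is admissible, then so is $\theta'=\min(2\theta,1/d)$.

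Let $q=\den(f)$. For $x,h\in G$ and $t\ge0$ we have
\[
f(xh^t)-f(x)=\sum_{i=1}^d\binom ti f\big(x(h-1)^i\big).
\]
The coefficients are rational, so the right side has the form appearing in \eqref{onevar}. Taking $t=1$ shows that the modulus there is a multiple of the order $m(x,h)$ of $f(xh)-f(x)$. This order divides $q$.

Choose $x,h$ independently and uniformly. Then $xh^t$ is uniform for each $t$, and the pair $(x,xh)$ is uniform on $G^2$. Averaging over $t$ first, we obtain
\begin{equation}\label{lines}
\bias(f)\ll q^\ep\,\mE_{x,h}\,m(x,h)^{-1/d}\le q^\ep\sum_{m\mid q}m^{-1/d}\,\mP_{x,y\in G}\big(mf(x)=mf(y)\big).
\end{equation}
The polynomial $mf$ has denominator $q'=q/m$. For each $u\mid q'$, at most $u$ residues $a$ modulo $q'$ satisfy $\den(amf)=u$. Using orthogonality, the admissibility of $\theta$, the inequality $2\theta\le1$ and the divisor bound, we get
\[
\mP_{x,y}\big(mf(x)=mf(y)\big)=\frac1{q'}\sum_{a\bmod q'}\bias(amf)^2\ll\frac{q^\ep}{q'}\sum_{u\mid q'}u^{1-2\theta}\ll q^\ep(q/m)^{-2\theta}.
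\]
Finally, $m^{-1/d}(q/m)^{-2\theta}\le q^{-\theta'}$. So \eqref{lines} gives $\bias(f)\ll q^{-\theta'+\ep}$.
\end{proof}

\section{Sampling on every translate}\label{sec-sample}

For a tuple $\mathbf h=(h_1,\dots,h_K)\in G^K$, let $\mu_{\mathbf h}$ be the distribution of
\[
y=h_1^{t_1}\cdots h_K^{t_K},
\]
where the $t_i$ are independent and uniform in $\{0,\dots,p-1\}$. Define
\[
\err(f,\mathbf h)=\max_{x\in G}\big|\mE_{y\sim\mu_{\mathbf h}}\,e(f(xy))-b(f)\big|.
\]
The proof of the next proposition adapts the argument by which Viola \cite{vi} showed that a sum of $d$ small-bias generators fools polynomials of degree $d$ over a finite field. The division into a biased and an unbiased case is his. We need to observe that both cases survive taking the maximum over $x$, and that neither uses commutativity. The sample then only has to work for one polynomial, so its size does not depend on $|G|$.

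\begin{proposition}[Uniform sampling]\label{sample}
Let $f$ have degree $\le d$ and let $l\ge1$. Then
\[
\mE_{\mathbf h\in G^{dl}}\,\err(f,\mathbf h)\le\eta_d:=16\,p^{-l/2^d}.
\]
\end{proposition}

\begin{proof}
We use induction on $d$. For $d=0$ the error is zero. Let $d\ge1$, and abbreviate $\eta=\eta_{d-1}$ and $b=b(f)$. Write $\mathbf h=(\mathbf h',\mathbf h'')\in G^{(d-1)l}\times G^l$. A sample from $\mu_{\mathbf h}$ has the form $y=y'z$, where $y'\sim\mu_{\mathbf h'}$ and $z\sim\mu_{\mathbf h''}$ are independent. Put
\[
S(x)=\mE_{y\sim\mu_{\mathbf h}}\,e(f(xy)).
\]

We first note that if $\phi$ has degree $\le d-1$, then
\begin{equation}\label{lower}
\mE_{\mathbf h}\,\err(\phi,\mathbf h)\le\eta.
\end{equation}
Indeed, the translates $\phi_z(u)=\phi(uz)$ have degree $\le d-1$ and satisfy $b(\phi_z)=b(\phi)$. So $\err(\phi,\mathbf h)\le\mE_z\err(\phi_z,\mathbf h')$. Since $z$ is independent of $\mathbf h'$, the inductive hypothesis applies.

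\textbf{The first estimate} is useful when $|b|$ is large. For every $u\in G$ we have $\bar b\,e(f(u))=\mE_{g\in G}\,e(-f^g(u))$. Average this identity once over $u=xy$ and once over $u\in G$, and subtract. The result is
\[
\bar b\,(S(x)-b)=\mE_{g\in G}\Big[\mE_y\,e(-f^g(xy))-b(-f^g)\Big].
\]
Hence $|b|\err(f,\mathbf h)\le\mE_g\err(-f^g,\mathbf h)$. By \eqref{lower},
\begin{equation}\label{first}
|b|\cdot\mE_{\mathbf h}\,\err(f,\mathbf h)\le\eta.
\end{equation}

\textbf{The second estimate} is useful when $|b|$ is small. Let $z,z'$ be independent samples from $\mu_{\mathbf h''}$. The polynomial $f_{z,z'}(u)=f(uz)-f(uz')$ has degree $\le d-1$, because $z-z'\in I$. By Cauchy--Schwarz,
\[
|S(x)|^2\le\mE_{y'}\big|\mE_z\,e(f(xy'z))\big|^2=\mE_{z,z'}\mE_{y'}\,e(f_{z,z'}(xy')).
\]
Therefore
\begin{equation}\label{cs}
\max_x|S(x)|^2\le\mE_{z,z'}\,b(f_{z,z'})+\mE_{z,z'}\err(f_{z,z'},\mathbf h'),
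\end{equation}
where the first term on the right is real by symmetry. By the inductive hypothesis, the second term has expectation at most $\eta$.

To bound the first term, write $\mathbf h''=(g_1,\dots,g_l)$ and fix the exponent vectors $t,t'$ of $z,z'$. They are equal with probability $p^{-l}$. Suppose they are not, and let $j$ be the first index at which they differ. Then
\[
z^{-1}z'=v\,g_j^{\,t'_j-t_j}\,v',
\]
where $v,v'$ depend only on $g_{j+1},\dots,g_l$. Since $0<|t'_j-t_j|<p$, the exponent is coprime to $|G|$, so raising to this power permutes $G$. Thus $z^{-1}z'$ is uniform when $\mathbf h''$ is. It follows that
\[
\mE_{\mathbf h''}\,b(f_{z,z'})=\mE_{\mathbf h''}\mE_{u\in G}\,e\big(f(u)-f(uz^{-1}z')\big)=|b|^2.
\]
So the expectation of \eqref{cs} is at most $|b|^2+p^{-l}+\eta\le|b|^2+2\eta$. Since $\err(f,\mathbf h)\le|b|+\max_x|S(x)|$, we conclude that
\begin{equation}\label{second}
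\mE_{\mathbf h}\,\err(f,\mathbf h)\le2|b|+\sqrt{2\eta}.
\end{equation}

Use \eqref{first} if $|b|\ge\sqrt\eta$, and \eqref{second} otherwise. In both cases the expected error is at most $4\sqrt\eta=\eta_d$.
\end{proof}

\section{Rounding the approximation}\label{sec-round}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\delta=p^{-s}$ and $q=\den(f)$. By Lemma \ref{weak}, $q\le p^{2C_ds}$. Put
\[
l=\big\lceil2^d\log_p(32q/\delta)\big\rceil,\qquad K=dl.
\]
Then $K\le As$ for a constant $A=A(d)\ge1$. By Proposition \ref{sample} we can fix $\mathbf h\in G^K$ with $\err(f,\mathbf h)\le\delta/(2q)$.

For a vector $a$ of $K$ non-negative integers with sum $|a|$, define
\[
f_a(x)=f\big(x(h_1-1)^{a_1}\cdots(h_K-1)^{a_K}\big).
\]
This is a derivative of order $|a|$, and at most $K^j$ of the vectors $a$ have $|a|=j$. We claim that $f$ is a function of the $f_a$ with $1\le|a|\le d-1$.

Suppose that all of these agree at two points $x,x'$. The $f_a$ with $|a|\ge d$ are constant, so they agree there too. For $y=h_1^{t_1}\cdots h_K^{t_K}$, expanding each factor in powers of $h_i-1$ gives
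\[
f(xy)-f(x)=\sum_{a\ne0}\binom{t_1}{a_1}\cdots\binom{t_K}{a_K}f_a(x)=f(x'y)-f(x').
\]
With $S(x)=\mE_{y\sim\mu_{\mathbf h}}e(f(xy))$ as before, this implies
\[
S(x')=e\big(f(x')-f(x)\big)S(x).
\]
Both $S(x)$ and $S(x')$ are within $\delta/(2q)$ of $b(f)$. In particular $|S(x)|\ge\delta/2$, and so
\[
\big|e(f(x')-f(x))-1\big|=\frac{|S(x')-S(x)|}{|S(x)|}\le\frac2q.
\]
But $e(f(x')-f(x))$ is a $q$-th root of unity, and a $q$-th root of unity other than $1$ is at distance at least $4/q$ from $1$. Hence $f(x)=f(x')$, which proves the claim.

For $a\ne0$, the polynomial $f_a$ has degree $\le d-1$ and takes values in $f(I)=\mZ/q\mZ$. This gives the bound on the rank.
\end{proof}

\section{Communication complexity}\label{sec-comm}

In this section $G=G_1\times\dots\times G_k$, and polynomials take values in $\mZ/2\mZ$. Call a function \emph{split} if it is a sum of functions each of which omits some coordinate. A split function can be computed with $k$ bits: assign each summand to a player who can see its arguments, and let each player announce the sum of their terms. Derivatives of split functions are split.

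Let $\mathcal K$ be the convex hull of the functions $\pm1_C$, where $C$ runs over cylinder intersections. By the minimax theorem,
\begin{equation}\label{margin}
\disc(f)=\max_{\phi\in\mathcal K}\,\min_{x\in G}\,(-1)^{f(x)}\phi(x).
\end{equation}
For example, if $f^{-1}(1)$ is a union of cylinder intersections $C^1,\dots,C^M$, then $\phi=(1-2\sum_i1_{C^i})/(2M+1)$ shows that $\disc(f)\ge1/(2M+1)$. This is the bound for nondeterministic complexity mentioned after Theorem \ref{comm}. We need another standard consequence of \eqref{margin}.

\begin{claim}[Derivatives]\label{deriv}
If $f'$ is a derivative of $f$ of order $j$, then $\sigma(f')\le2^j\sigma(f)$.
\end{claim}

\begin{proof}
The intersection of two cylinder intersections is a cylinder intersection, so $\mathcal K$ is closed under multiplication. By \eqref{margin}, $\disc(f_1+f_2)\ge\disc(f_1)\disc(f_2)$. Translations act coordinatewise, so they preserve the discrepancy. Since $f'$ is a sum of $2^j$ translates of $f$, we get $\disc(f')\ge\disc(f)^{2^j}$.
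\end{proof}

We also use the Cauchy--Schwarz inequality of Babai, Nisan and Szegedy \cite{bns}, in the form given in \cite{ra}. For every cylinder intersection $C$,
\begin{equation}\label{box}
\big|\mE_{x\in G}\,1_C(x)(-1)^{f(x)}\big|^{2^k}\le\mE_{x^0,x^1\in G}\,(-1)^{\sum_{\omega\in\{0,1\}^k}f(x_1^{\omega_1},\dots,x_k^{\omega_k})}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{comm}]
We use induction on $d$. View each $G_i$ as a subgroup of $G$, so that $x=x_1\cdots x_k$. If $k>d$, expand the identity
\[
f\big((x_1-1)\cdots(x_{d+1}-1)\,x_{d+2}\cdots x_k\big)=0.
\]
It expresses $f(x)$ as a sum of terms each omitting one of $x_1,\dots,x_{d+1}$. So $D(f)\le d+1$. This covers the base case $d=1$.

Now let $k\le d$ and write $\sigma=\sigma(f)$. Take $\lambda$ to be uniform in the definition of discrepancy, and apply \eqref{box}. By averaging, we can fix $x^0\in G$ so that the function
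\[
\phi(x^1)=\sum_{\omega\in\{0,1\}^k}f(x_1^{\omega_1},\dots,x_k^{\omega_k})
\]
has bias at least $\disc(f)^{2^k}\ge p^{-s}$, where $s=2^d\sigma$. Each summand is a translate of $f$ composed with a coordinate projection, which is an endomorphism of $G$. Hence $\phi$ has degree $\le d$. The summand with $\omega=(1,\dots,1)$ is $f$, so $\phi-f$ is split.

By Theorem \ref{main}, $\phi$ is a function of its derivatives of orders $1\le j\le d-1$, with at most $(As)^j$ of order $j$. A derivative of $\phi$ of order $j$ is the sum of a split function and the corresponding derivative $f'$ of $f$. The polynomial $f'$ has degree $\le d-j$. So by the inductive hypothesis and Claim \ref{deriv},
\[
D(f')\le C(d-j)\,(2^j\sigma)^{d-j-1}.
\]
The players compute all of these derivatives of $\phi$ at the input $x$, which determines $\phi(x)$. With $k$ more bits they obtain $f(x)$. Altogether,
\[
D(f)\le k+\sum_{j=1}^{d-1}(2^dA\sigma)^j\Big(k+C(d-j)(2^j\sigma)^{d-j-1}\Big)\le C(d)\,\sigma^{d-1}
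\]
for a suitable constant $C(d)$.
\end{proof}

\end{document}
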